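\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{X}{X}[section]
\newtheorem{theorem}[X]{Theorem}
\newtheorem{proposition}[X]{Proposition}
\newtheorem{lemma}[X]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[X]{Definition}
\newtheorem{example}[X]{Example}
\newtheorem{plain}[X]{}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\Af{\mathbb A_f^p}
\newcommand\Mot{\mathsf{Mot}}
\newcommand\Rep{\mathsf{Rep}}
\newcommand\fq{\mathfrak q}
\newcommand\fp{\mathfrak p}
\newcommand\cM{\mathcal M}
\newcommand\cH{\mathcal H}
\newcommand\cF{\mathcal F}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\Spec{Spec}
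\DeclareMathOperator\LR{LR}

\begin{document}

\title{Moduli of Abelian Motives\\ for Arbitrary Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Langlands and Rapoport describe the points modulo $p$ of a Shimura variety in
terms of morphisms out of the motivic gerbe. Their description makes sense for
groups and cocharacters that belong to no Shimura datum. We prove that it still
describes an algebraic variety, for groups of every type and for cocharacters
that need not be minuscule, provided that the residue degree of the prime is
large compared with the cocharacter. In particular, we obtain analogues in
characteristic $p$ of Shimura varieties of types $G_2$, $F_4$, and $E_8$.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $\F$ be an algebraic closure of $\F_p$. Reworking Langlands and Rapoport
(1987), Milne (2003) constructed a gerbe $\mathsf P$ that would be the gerbe of
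fibre functors on the abelian motives over $\F$ if the Hodge conjecture held for
CM abelian varieties. That conjecture is now a theorem (OpenAI 2026a). A morphism
from $\mathsf P$ to the gerbe of torsors under a group $G$ is therefore a motive
$M$ with $G$-structure.

The gerbe was introduced in order to write down the sets
\[
\LR_K(\mu)=\coprod_M I_M(\Q)\backslash\bigl(X^p(M)/K\times X_\mu(M)\bigr).
\]
Here $X^p(M)$ is the set of level structures on $M$ away from $p$, $X_\mu(M)$ is
an affine Deligne--Lusztig set, and $I_M(\Q)$ is the automorphism group of $M$
(see \S2). When $G$ and $\mu$ come from a Shimura datum, a set of this shape is
conjectured to be the set of $\F$-points of the Shimura variety. For data of
abelian type this was proved, up to a twist, by Kisin (2017) and by Kisin, Shin,
and Zhu (2021).

No Shimura datum is needed to define $\LR_K(\mu)$, and $\mu$ need not be
minuscule. Over a function field, the analogous sets are accounted for by moduli
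of shtukas, which exist for all $G$ and $\mu$ (Arasteh Rad and Hartl 2016). One
hopes for such spaces over number fields (Scholze 2018), but there is, for
example, no Shimura variety of type $G_2$, $F_4$, or $E_8$. We construct the
varieties in characteristic $p$ that the sets predict, at primes of large degree.
The following is a special case of Theorem \ref{hyp}.

\begin{main}
Let $G_0$ be a connected reductive group over a totally real field $F$, compact
at all real primes, and let $G=\Res_{F/\Q}G_0$. Suppose that $p$ is unramified in
$F$ and that $G_0$ is split at the primes over $p$. Let $\fp|p$ have residue
degree $f$, and let $\mu$ be a dominant cocharacter of $G_0$ over $F_\fp$ lying in
the coroot lattice. If $f\ge4c(\mu)$, then for all sufficiently small $K$ there is
a nonempty smooth quasi-projective perfect variety $S_K$ over $\F_{p^f}$, of pure
dimension $\langle2\rho,\mu\rangle$, such that
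\[
S_K(\F)\cong\LR_K(\mu)
\]
compatibly with the Frobenius map and the Hecke operators. If
$f\ge4c(\mu)+\langle2\rho,\mu\rangle$, then $S_K$ is open in a smooth projective
perfect variety to which these operators extend.
\end{main}

The number $c(\mu)$ is the largest absolute value of a weight of $\mu$ on a
suitable representation of $G_0$. For $G_2$, $F_4$, and $E_8$ the adjoint
representation will do. With $\mu$ the coroot of the highest root, the condition
is then $f\ge8$, and the dimensions are $6$, $16$, and $58$.

The article is arranged as follows.

In \S1 we recall what is known about abelian motives over $\F$. In \S2 we define
the sets at a general level at $p$, and state the main result, Theorem
\ref{mainthm}. It asserts that, under a bound on the slopes, they are the points
of projective varieties.

In \S\S3--4 we turn a motive with small slopes into an abelian variety, and its
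tensor square into a second abelian variety, in a way that works in families. The
tensors defining $G$ then become homomorphisms of abelian schemes.

In \S5 we construct the varieties, and in \S6 we determine their local structure.
In \S7 we deduce the theorem stated above.

The closest earlier work is that of B\"ultel, to whom the idea of \S\S3--4 is due.
He used it to construct curves of abelian varieties with prescribed monodromy
group (2005), and smooth models of some Shimura varieties of types $B$, $C$, and
$E_7$ (2008). As he points out, the latter construction gives no interpretation
in terms of motives. What is new here is the moduli variety itself, for arbitrary
$G$ and without a minuscule hypothesis, together with the description of all its
points and of its singularity-free strata. The restriction on the degree is a real
limitation of the method; see the notes to \S7.

\subsection*{Notations and conventions}

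We write $W$ for $W(\F)$, $B$ for $W[1/p]$, and $\sigma$ for the Frobenius
automorphism of Witt vectors. The Frobenius of an isocrystal is $\Phi$. An
$F$-isocrystal on a scheme is an $F$-crystal up to isogeny.

For an abelian variety $A$, $hA$ is the motive $h^1(A)$. Its prime-to-$p$ \'etale
and its crystalline realizations are $H_f^p(A)$ and $H_p(A)$. Rings act on $A$ so
as to act on the left on these.

A \emph{perfect variety} is the perfection of a separated scheme of finite type
over $\F$ or over a finite field. It is \emph{smooth} if, \'etale locally, it is
the perfection of an affine space. When $\Spec R$ is a perfect variety over $\F$,
an element of $W(R)[1/p]$ is zero (resp.\ integral) if and only if it is so at
every closed point. Identities and inclusions of lattices over $W(R)$ can
therefore be checked at closed points.

\section{Review of abelian motives}

\subsection{Motives with $G$-structure}

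\begin{plain}\label{facts}
Let $\Mot$ be the category of motives generated by the abelian varieties over
$\F$, with algebraic cycles modulo numerical equivalence as correspondences. We
need the following facts.
\begin{enumerate}
\item[(a)] $\Mot$ is a semisimple Tannakian category over $\Q$. \'Etale and
crystalline cohomology define exact tensor functors $\omega_f^p$ and $\omega_p$ on
it. The morphisms $hA\to hA'$ are the quasi-homomorphisms $A'\to A$, and a motive
of weight $1$ with all its slopes in $[0,1]$ is isomorphic to some $hA$.
\item[(b)] $\Mot$ has a canonical polarization. The positive pairings on $hA$ are
those defined by the quasi-polarizations of $A$. On the motives of weight $0$
there is a real fibre functor $\omega_\infty$ such that a symmetric form is
positive if and only if its image under $\omega_\infty$ is positive definite.
\item[(c)] Let $A$ be an abelian variety over $\Q^{\rm al}$ with good reduction at
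a place over $p$. Each rational Hodge class on $A$ specializes to the class of a
single rational algebraic cycle on the reduction, simultaneously in crystalline
cohomology and in $\ell$-adic cohomology for all $\ell\ne p$.
\end{enumerate}
Statements (a) and (b) follow from the Hodge conjecture for CM abelian varieties
(OpenAI 2026a, Theorem 1.1) by Milne (1994, 1999, 2002). Statement (c) is proved
in OpenAI (2026b). For a survey, see Milne (2026).
\end{plain}

\begin{plain}\label{Gmot}
Fix a connected reductive group $G$ over $\Q$ and a real fibre functor $\xi$ on
$\Rep(G_\R)$ whose automorphism group $G^\xi$ has $G^\xi(\R)$ compact. The main
example is that in which $G(\R)$ is compact and $\xi$ is the forgetful functor.
Another is the twist of the forgetful functor by the Cartan involution of an
adjoint Shimura datum.

A \emph{$G$-motive} is an exact tensor functor $M\colon\Rep(G)\to\Mot$. We call
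it \emph{admissible} if its values have weight $0$ and
$\omega_\infty\circ M\approx\xi$. Its group of automorphisms is denoted $I_M(\Q)$.
\end{plain}

\subsection{Quadratic representations}

\begin{definition}
A faithful representation $V$ of an algebraic group is \emph{quadratic} if the
group is the stabilizer in $\GL(V)$ of finitely many elements of the spaces
$\Hom(V^{\otimes i},V^{\otimes j})$ with $0\le i,j\le2$.
\end{definition}

\begin{example}\label{quad}
(a) Every reductive group in characteristic zero has a quadratic representation.
Indeed, let $U$ be a faithful representation with a nondegenerate invariant form.
The group is the stabilizer of the form and of finitely many vectors in
$V=U\oplus U^{\otimes2}\oplus\cdots\oplus U^{\otimes m}$, for some $m$ (Deligne
1982, 3.1). Add to these tensors the projections onto the summands and the
truncated product $V\otimes V\to V$.

(b) The adjoint representation of an adjoint group with no outer automorphisms is
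quadratic, the tensor being the bracket.

(c) If $V_0$ is quadratic for a group $G_0$ over a number field $F$, then it is
quadratic over $\Q$ for $\Res_{F/\Q}G_0$. Add the action of $F$ to the tensors,
and note that $V_0\otimes_FV_0$ is a summand of $V_0\otimes_\Q V_0$.
\end{example}

\begin{plain}\label{normal}
Fix a quadratic representation of $G$, and let $V$ be its direct sum with a
trivial line $\Q e$. Choose an invariant symmetric form $q$ on $V$ such that
$\xi(q)$ is positive definite and $e$ is a unit vector orthogonal to the other
summand. This is possible because positivity is an open condition on real
invariant forms. Let $e^\vee=q(e,-)$. With the help of $e$ and $e^\vee$, each of
the defining tensors, and $q$ itself, can be encoded as an endomorphism of
$V\otimes V$. Thus $G$ is the stabilizer in $\GL(V)$ of a tuple
\[
s=(e,e^\vee,a_1,\dots,a_m),\qquad a_i\in\End(V\otimes V),
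\]
and we may assume that the set of the $a_i$ is stable under taking adjoints.

A $G$-motive $M$ is admissible if and only if $M(V)$ has weight $0$ and $M(q)$ is
positive. For the sufficiency, note that each class in $H^1(\R,G^\xi)$ is
represented by an element of $G^\xi(\R)$ of square $1$ (Serre 1997, III 4.5), and
that the twist of $\xi(q)$ by this element is positive definite only when the
element is $1$.
\end{plain}

\begin{lemma}\label{hensel}
{\rm(a)} The $\GL(V)$-orbit of $s$ is closed.

{\rm(b)} Let $\Lambda$ be a lattice in $V_B$. There is an integer $N$ with the
following property. For every $p$-adically complete $p$-torsion-free $W$-algebra
$\cO$, each $\cO[1/p]$-point of the orbit that is congruent to $s$ modulo $p^N$ is
of the form $gs$ with $g\in1+p^2\End(\Lambda)\otimes\cO$.
\end{lemma}

\begin{proof}
(a) It suffices to treat the tuple $\xi(s)$ on the Euclidean space $\xi(V)$. The
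contributions of $e$ and $e^\vee$ to the moment map cancel, and
$\sum[a_i,a_i^*]=0$. Hence the orbit is closed by Kempf and Ness (1979).

(b) The orbit map is smooth, and so it has a rigid analytic section, taking $s$
to $1$, on a small affinoid neighbourhood of $s$ in the orbit. Evaluate this
section at the given point.
\end{proof}

\section{The sets of Langlands and Rapoport}

\begin{plain}\label{chains}
A \emph{chain} in a finite-dimensional $B$-space is a decreasing left-continuous
family $\Lambda=(\Lambda_r)_{r\in\R}$ of $W$-lattices with
$\Lambda_{r+1}=p\Lambda_r$. Two chains are \emph{close} if
\[
\Lambda_{r+1/4}\subset\Lambda'_r\subset\Lambda_{r-1/4}\quad\text{for all }r.
\]
This relation is symmetric. Over a perfect ring $R$, a chain is a family of
projective $W(R)$-lattices that is locally a base change of a chain over $W$.

Fix a chain $\Lambda^\circ$ in $V_B$ whose stabilizer $P\subset G(B)$ contains an
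Iwahori subgroup. (A chain in the original quadratic representation is extended to
$V_B$ by using the lattices $p^{\lceil r\rceil}We$ on the new summand.) An element
$b\in G(B)$ is \emph{small} if $b\sigma\Lambda^\circ$ is close to $\Lambda^\circ$.
This depends only on the double coset $Pb\,\sigma(P)$, and so does the number
\[
d(b)=\text{the dimension of the $P$-orbit of }(b\sigma)^{-1}\Lambda^\circ .
\]
A \emph{bound} is a finite union $\Omega$ of double cosets $Pb\,\sigma(P)$ whose
image in the Witt vector affine flag variety is closed. It is \emph{small} if its
elements are. The closure of a small double coset is a small bound.
\end{plain}

\begin{plain}\label{sets}
Let $M$ be a $G$-motive. Let $X^p(M)$ be the set of tensor isomorphisms from the
forgetful functor over $\Af$ to $\omega_f^p\circ M$. For a tensor isomorphism
$\psi$ from the forgetful functor over $B$ to $\omega_p\circ M$, write
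$\psi^{-1}\Phi\psi=b_\psi\sigma$, and let
\[
X_\Omega(M)=\{\psi\mid b_\psi\in\Omega\}/P .
\]
The class of $\psi$ is determined by the chain $\psi\Lambda^\circ$ in
$\omega_pM(V)$. For a compact open subgroup $K$ of $G(\Af)$, define
\[
\LR_K(\Omega)=\coprod_M I_M(\Q)\backslash\bigl(X^p(M)/K\times X_\Omega(M)\bigr),
\]
where $M$ runs over the isomorphism classes of admissible $G$-motives. The group
$G(\Af)$ acts on the tower of these sets. If $\sigma^m$ preserves $\Lambda^\circ$
and $\Omega$, then $\Phi^m$ acts on them by $\Lambda\mapsto\Phi^m\Lambda$.
\end{plain}

\begin{theorem}\label{mainthm}
Let $\Omega$ be a small bound. For all sufficiently small $K$ there is a
projective perfect variety $S_K(\Omega)$ over $\F$ whose set of $\F$-points is
$\LR_K(\Omega)$, and the following hold.
\begin{enumerate}
\item[\rm(a)] The varieties form a tower with finite \'etale transition maps, and
the action of $G(\Af)$ on the tower is algebraic.
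\item[\rm(b)] If $\sigma^m$ preserves $\Lambda^\circ$ and $\Omega$, then the tower
and the action descend to $\F_{p^m}$, with $\Phi^m$ as the Frobenius map.
\item[\rm(c)] Each double coset $Pb\,\sigma(P)\subset\Omega$ defines a locally
closed subvariety $S_K(b)$, which is empty or smooth of pure dimension $d(b)$.
\end{enumerate}
\end{theorem}

The variety is characterized by the moduli problem in \ref{families}. The proof
occupies the next four sections.

\paragraph{Notes.}
For motives with $G$-structure, and the formulation of the conjecture of Langlands
and Rapoport in these terms, see Milne (2007). We have kept the local conditions of
Langlands and Rapoport. To single out a Shimura variety one imposes a further
condition involving the abelianization of $G$, which we omit. It is empty when $G$
is semisimple and simply connected.

\section{Motives with small slopes}

\subsection{Passage to abelian varieties}

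\begin{plain}\label{aux}
Choose an imaginary quadratic field $L$ in which $p=\fq\bar\fq$ splits, and a
totally real cyclic quartic field in which $p$ is inert. (The latter exists by the
Grunwald--Wang theorem.) Let $E$ be their composite and $\tau$ a generator of
$\mathrm{Gal}(E/L)$. We index the four embeddings $E\to B$ that induce $\fq$ by
$\Z/4\Z$, so that $\sigma$ adds $1$ to the index.

Let $A_1$ be an elliptic curve over $W$ with complex multiplication by $L$ such
that the $\fq$-part of its $H^1$ has Hodge type $(0,1)$, hence slope $0$. Let
$A_0$ be the reduction of an abelian fourfold with complex multiplication by $E$
such that exactly one of the four embeddings has type $(1,0)$. Let $\lambda_0$ be
a polarization of $A_0$ inducing complex conjugation on $E$.

The $\fq$-part of $H_p(A_0)$ has slope $1/4$. It has a basis
$(\epsilon_i)_{i\in\Z/4\Z}$, adapted to the embeddings, with
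\[
\Phi\epsilon_0=\epsilon_1,\quad\Phi\epsilon_1=\epsilon_2,\quad
\Phi\epsilon_2=\epsilon_3,\quad\Phi\epsilon_3=p\epsilon_0 .
\]
By Honda--Tate theory, $D=\End(hA_0)$ is a central division algebra of degree $4$
over $L$. It is generated by $E$ and one further element $j$, and its commutant in
each realization of $hA_0$ is spanned by $L$.

For a motive $H$ with an action of $E$, or a realization of one, put
\[
c(H)=H\otimes_EH^{\tau^2}\otimes_L(hA_1)^\vee .
\]
Here $H^{\tau^2}$ is $H$ with the action of $E$ twisted by $\tau^2$, and the dual
is $L$-linear. The motive $X_0=c(hA_0)$ has rank one over $E$, and for every motive
$M$,
\[
c(M\otimes hA_0)\cong M\otimes M\otimes X_0 .
\]
\end{plain}

Let $M$ be a $G$-motive, and let $H=M(V)\otimes hA_0$. Then $H$ carries an action
of $D$, the pairing $M(q)\otimes\lambda_0$, and morphisms
\[
e\colon hA_0\to H,\qquad e^\vee\colon H\to hA_0,\qquad a_i\colon c(H)\to c(H).
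\]
We call all these the \emph{structure maps}. Those on $V\otimes hA_0$, which comes
from the trivial $G$-motive, are the \emph{standard} ones.

\begin{proposition}\label{dict}
{\rm(a)} If $M$ is admissible and the slopes of $M(V)$ lie in $[-1/4,1/4]$, then
$M(V)\otimes hA_0$, with its pairing, is the motive of a quasi-polarized abelian
variety.

{\rm(b)} Let $A$ be a quasi-polarized abelian variety with an action of $D$ and
with morphisms $e$, $e^\vee$, $a_i$ as above for $H=hA$. Suppose that an
isomorphism $\eta\colon V\otimes H_f^p(A_0)\to H_f^p(A)$ carries the standard
structure maps to those of $A$. Then there are an admissible $G$-motive $M$ and an
isomorphism $M(V)\otimes hA_0\cong hA$ respecting the structure maps. They are
unique up to a unique isomorphism, and $\eta$ comes from an element of $X^p(M)$.
\end{proposition}

\begin{proof}
(a) The motive has weight $1$. Its slopes lie in $[0,1/2]$ at $\fq$ and in
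$[1/2,1]$ at $\bar\fq$, and its pairing is positive. Apply \ref{facts}(a,b).

(b) We first check that $G$ is the group scheme of automorphisms of
$V\otimes H^1(A_0,\Q_\ell)$ respecting the structure maps. An automorphism that
commutes with $D$ is a point $g$ of $\Res_{L/\Q}\GL(V_L)$. It respects $e$,
$e^\vee$, and the $a_i$ if and only if it lies in $\Res_{L/\Q}G_L$, and then it
preserves the $L$-bilinear extension of $q$. It respects the pairing if and only if
it preserves the hermitian extension of $q$. Given the first condition, this means
that $g=\bar g$.

The isomorphisms $V\otimes hA_0\to hA$ respecting the structure maps form an affine
scheme $\mathcal T$ in $\Mot$, on which $G$ acts. Its $\ell$-adic realization is a
$G$-torsor, because it has the point $\eta_\ell$. Hence $\mathcal T$ is a
$G$-torsor in $\Mot$. Twisting representations by $\mathcal T$ defines $M$. Any
other solution has $\mathcal T$ as its torsor, and $\eta$ is a point of
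$\omega_f^p(\mathcal T)$. Finally, $M(V)$ has weight $0$, and $M(q)$ is positive
because $M(q)\otimes\lambda_0$ is. Therefore $M$ is admissible by \ref{normal}.
\end{proof}

\subsection{The Dieudonn\'e lattice}

For an abelian scheme $A$ in characteristic $p$ with an action of $D$, define
\[
M_p(A)=\Hom_D\bigl(H_p(A_0)_\fq,\,H_p(A)_\fq\bigr).
\]
This is an $F$-isocrystal, and $H_p(A)_\fq=\bigoplus_iM_p(A)\epsilon_i$. In the
situation of \ref{dict}, it is $\omega_pM(V)$.

Let $\Lambda$ be a chain in $M_p(A)$ such that $\Phi\Lambda$ is close to $\Lambda$.
Put
\[
N_0=\Lambda_0,\qquad N_1=\Phi\Lambda_0,\qquad N_2=\Phi^2\Lambda_0,\qquad
N_3=\Phi\Lambda_{-1/2}.
\]
Let $N(\Lambda)$ be the lattice in $H_p(A)$ whose $\fq$-part is
$\bigoplus N_i\epsilon_i$ and whose $\bar\fq$-part is the dual of this under the
polarization.

\begin{lemma}\label{lattice}
We have $pN(\Lambda)\subset\Phi N(\Lambda)\subset N(\Lambda)$. If $\Lambda$ comes
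from an element of $X_\Omega(M)$, then the cokernel of $\Phi$ on the $\fq$-part has
lengths $n_0,0,0,n_3$ at the indices $0,1,2,3$, where $n_0$ and $n_3$ are the
lengths of $\Lambda^\circ_0/\Lambda^\circ_{1/2}$ and
$\Lambda^\circ_{-1/2}/\Lambda^\circ_0$.
\end{lemma}

\begin{proof}
By definition, $\Phi N_0=N_1$ and $\Phi N_1=N_2$. From
$\Lambda_{r+1/2}\subset\Phi^2\Lambda_r\subset\Lambda_{r-1/2}$, with $r=0$ and
$r=1/2$, we get
\[
pN_3\subset\Phi N_2\subset N_3,\qquad pN_0\subset p\Phi N_3\subset N_0 .
\]
This proves the inclusions at $\fq$, and those at $\bar\fq$ follow by duality.
Since $G\subset\mathrm O(q)$, the lattices $\Phi^2\Lambda_r$ and $\Lambda_r$ have
the same volume. This gives the lengths.
\end{proof}

\section{The tensor square of an abelian scheme}

\begin{plain}\label{pel}
The group $G(\Af)$ is a closed subgroup of the unitary group of the $E$-module
$V\otimes H_f^p(A_0)$. Fix a neat compact open subgroup of the latter. We say that
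$K$ is \emph{sufficiently small} if it lies in this subgroup. There is then a neat
compact open subgroup $K'$ of the unitary group with $K'\cap G(\Af)=K$.

Let $\cM$ be the $W$-scheme classifying the following data:
\begin{itemize}
\item[--] an abelian scheme $A$ up to prime-to-$p$ isogeny, with an action of
$\cO_E$, such that the $\fq$-part of its bundle of invariant differentials has
ranks $0,0,n_3,n_0$ at the indices $0,1,2,3$;
\item[--] a prime-to-$p$ quasi-polarization inducing complex conjugation on $E$;
\item[--] a $K'$-orbit of $E$-linear isomorphisms
$V\otimes H_f^p(A_0)\to H_f^p(A)$ preserving the pairings.
\end{itemize}
We may assume that $\cM$ is nonempty. By considering $A\times A_1$, with a fixed
level structure on $A_1$, we see that $\cM$ is open and closed in the base change
to $W$ of one of the moduli schemes of Kottwitz (1992, \S5). The group of that
moduli problem consists of the pairs $(g,z)$ in which $z\in L^\times$ and $g$ is a
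unitary similitude with multiplier $z\bar z$.

Thus $\cM$ is smooth and quasi-projective. It is in fact projective: a nonzero
toric part in a semistable degeneration of $A$ would carry an action of $E$, and so
would contribute to the differentials at every index.
\end{plain}

\begin{proposition}\label{square}
Let $A$ be the universal abelian scheme. There is a polarized abelian scheme $C$
over $\cM_\F$, with an action of $E$, and there are isomorphisms
\[
H_f^p(C)\cong c(H_f^p(A)),\qquad H_p(C)\cong c(H_p(A))
\]
of lisse sheaves and of $F$-isocrystals on $\cM_\F$. At each closed point these are
the realizations of a single isomorphism $hC\cong c(hA)$ in $\Mot$. The
polarization of $C$ is that induced by the polarizations of $A$ and $A_1$.
\end{proposition}

\begin{proof}
Consider the variation of Hodge structures $c(H^1(A))$ over $\cM_{\mathbb C}$. Its
component at the index $i$ over $\fq$ is
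\[
H^1(A)_i\otimes H^1(A)_{i+2}\otimes H^1(A_1)_\fq^{-1}.
\]
One of $i$ and $i+2$ is $0$ or $1$, and the corresponding factor is purely of type
$(0,1)$, as is $H^1(A_1)_\fq$. Hence this component, and with it the whole
variation, has only the types $(1,0)$ and $(0,1)$.

The variation comes from the representation
$(g,z)\mapsto g\otimes g\otimes z^{-1}$, which is symplectic with multiplier
$z\bar z$. It therefore defines a morphism to a Siegel modular variety. We obtain an
abelian scheme $C$ over $\cM_B$ and an absolute Hodge isomorphism
$H^1(C)\cong c(H^1(A))$, whose \'etale and de Rham realizations are defined over
$\cM_B$ (see Kisin 2010, \S2.2).

The $\ell$-adic Tate modules of $C$ extend over $\cM$. By the criterion of
N\'eron--Ogg--Shafarevich, $C$ extends over the generic points of $\cM_\F$. On a
smooth $W$-scheme, an abelian scheme extends across any closed subset of the
special fibre that has codimension at least $2$ in the scheme (Vasiu and Zink
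2010). Thus $C$ extends over $\cM$, and so do its polarization and endomorphisms.

The de Rham isomorphism is horizontal, and it has bounded denominators because
$\cM$ is quasi-compact. It therefore defines an isomorphism of crystals up to
isogeny on $\cM_\F$. Since $\cM$ is smooth, each closed point of $\cM_\F$ lifts to
a $W$-point whose generic point is defined over a number field. By \ref{facts}(c),
the \'etale and crystalline isomorphisms at that closed point are realizations of
one morphism in $\Mot$. In particular, the crystalline isomorphism commutes with
$\Phi$ at every closed point, and hence everywhere.
\end{proof}

\paragraph{Notes.}
Two devices in \S\S3--4 are taken from B\"ultel (2005, 2008). One is to re-index
the lattices of an isocrystal along the embeddings of an auxiliary field, so as to
obtain a Dieudonn\'e module. The other is to use a tensor construction on a unitary
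Shimura variety that is definite at many places, so as to turn tensors into
endomorphisms. Our versions of them are simpler than his because we work up to
perfection and need only a tensor square. The last assertion of \ref{square} about
motives depends on \ref{facts}(c), and it is what allows us to identify the points.

\section{The moduli variety}

\subsection{The moduli problem}

\begin{plain}\label{families}
If $X_\Omega(M)$ is nonempty, then the slopes of $M(V)$ lie in $[-1/4,1/4]$. By
\ref{dict}, an element of $\LR_K(\Omega)$ therefore gives a quasi-polarized abelian
variety $A$ up to isogeny with an action of $D$, a $K$-orbit of isomorphisms
$\eta\colon V\otimes H_f^p(A_0)\to H_f^p(A)$, and a chain $\Lambda$ in $M_p(A)$.
These data determine the element, because $\eta K$ determines the realizations of
the structure maps, and hence the maps themselves.

A \emph{family} over a perfect variety $T$ over $\F$ consists of
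\begin{itemize}
\item[--] a quasi-polarized abelian scheme $A$ over $T$, up to isogeny, with an
action of $D$,
\item[--] a $K$-level structure $\eta K$, where $\eta$ is $D$-linear and preserves
the pairings, and
\item[--] a chain $\Lambda$ in $M_p(A)$,
\end{itemize}
such that the fibre at each closed point comes from an element of $\LR_K(\Omega)$.
We shall show that the functor of isomorphism classes of families is representable.
\end{plain}

\begin{plain}\label{hom}
Use a $K'$-stable lattice to fix $A$ and $C$ within their prime-to-$p$ isogeny
classes. There is an integer $n>0$ such that $n$ times each of the structure maps
$j,e,e^\vee,a_i$ preserves the Tate modules and Dieudonn\'e modules whenever the
level structure respects the structure maps, the Dieudonn\'e module of $A$ is
$N(\Lambda)$, and $(M_p(A),s,\Lambda)$ is isomorphic to $(V,s,\Lambda^\circ)$. Away
from $p$ this is clear. At $p$, the lattice $N(\Lambda)_\fq$ is at a bounded distance
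from $\bigoplus\Lambda_0\epsilon_i$, and the crystalline isomorphism of
\ref{square} has bounded denominators.

Consider the scheme over $\cM_\F$ of tuples of quasi-homomorphisms with denominator
$n$ that induce maps
\[
j\colon hA\to hA,\quad e\colon hA_0\to hA,\quad e^\vee\colon hA\to hA_0,\quad
a_i\colon hC\to hC .
\]
It is unramified over $\cM_\F$. Let $\cH$ be the locus in it on which some $\eta$ in
the $K'$-orbit carries the standard structure maps to the given ones. This is a
condition on sections of lisse sheaves, and so $\cH$ is open and closed. The traces
$\mathrm{Tr}(f^\dagger f)$ of the maps $f$ in the tuple are constant on $\cH$, and
so $\cH$ is finite over $\cM_\F$. The isomorphism $\eta$ is unique up to
$K'\cap G(\Af)=K$.

By \ref{square} and \ref{dict}(b), each closed point of $\cH$ determines an
admissible $G$-motive $M$ and an element of $X^p(M)/K$. Over $\cH$, the algebra $D$
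acts on $A$, and so $M_p(A)$ is defined. The structure maps give it a tuple of
horizontal $\Phi$-invariant tensors, again denoted $s$, which lies in the orbit of
\ref{hensel}(a). (On the perfection these assertions can be checked at closed
points, where they hold because $M_p(A)=\omega_pM(V)$.)

The index-$0$ component of the $\fq$-part of the crystal of $A$ is a lattice
$\Lambda_0$ in $M_p(A)$. Let $\cF\to\cH$ be the bundle of flags in
$\Lambda_0/p\Lambda_0$ of the same type as
$(\Lambda^\circ_r/\Lambda^\circ_1)_{0\le r\le1}$. It is projective over $\F$, and
its perfection carries a chain $\Lambda$ extending $\Lambda_0$. By \ref{dict} and
\ref{lattice}, $\LR_K(\Omega)$ is the set of closed points of $\cF$ at which
\begin{enumerate}
\item[(i)] $\Phi\Lambda$ is close to $\Lambda$, and $N(\Lambda)$ is the Dieudonn\'e
module of $A$; and
\item[(ii)] $(M_p(A),s,\Lambda,\Phi)\approx(V_B,s,\Lambda^\circ,b\sigma)$ for some
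$b\in\Omega$.
\end{enumerate}
Let $S(b)$ be the subset defined by a single double coset $Pb\,\sigma(P)$, and put
$\Lambda'=(b\sigma)^{-1}\Lambda^\circ$.
\end{plain}

\subsection{Representability}

We first prove two lemmas.

\begin{lemma}\label{local}
The set $S(b)$ is locally closed. \'Etale locally on the corresponding perfect
variety, there is an isomorphism
\[
\psi\colon(V,s,\Lambda^\circ,\Lambda')\otimes W(R)\longrightarrow
(M_p(A),s,\Lambda,\Phi^{-1}\Lambda).
\]
\end{lemma}

\begin{proof}
Condition (i) is closed. Let $\Spec R$ be a small affine open subset of the perfect
variety that it defines, and choose an isomorphism of chains
$\Lambda\approx\Lambda^\circ\otimes W(R)$. The tensors have bounded denominators,
and $\Phi^{-1}\Lambda_r$ is given by a subbundle of
$\Lambda_{r-1/4}/\Lambda_{r+1/4}$. Thus, for each $N$, the pair
$(s\bmod p^N,\,\Phi^{-1}\Lambda)$ is an $R$-point of a perfect variety $Z$. A change
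of the isomorphism acts on $Z$ through a perfect algebraic group, namely, a
truncation of the automorphism group of $\Lambda^\circ$.

The orbit of $(s\bmod p^N,\Lambda')$ in $Z$ is locally closed, and the orbit map has
sections \'etale locally. The inverse image of the orbit in $\Spec R$ is locally
closed and contains all the points of $S(b)$. \'Etale locally on it, we can choose
the isomorphism of chains so that $\Phi^{-1}\Lambda=\Lambda'$ and the tensors are
standard modulo $p^N$. For $N$ large, \ref{hensel}(b) makes them exactly standard by
means of an element $g\equiv1$ modulo $p^2$. Such a $g$ preserves both
$\Lambda^\circ$ and $\Lambda'$, and so we obtain $\psi$. Then
$\psi^{-1}\Phi\psi=hb\sigma$, where $h$ is a point of $G$ preserving
$\Lambda^\circ$. This shows also that the inverse image of the orbit is exactly
$S(b)$.
\end{proof}

\begin{lemma}\label{closed}
The set $\LR_K(\Omega)$ is closed in $\cF$.
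\end{lemma}

\begin{proof}
Let $z$ be a closed point of the closure of $S(b)$, with $b\in\Omega$. It satisfies
(i). Choose a morphism $\Spec R\to\cF$ that sends the closed point to $z$ and the
generic point into $S(b)$, where $R$ is the ring of integers in a completed
algebraic closure of $\F((t))$.

By \ref{hensel}(a), the isomorphisms $(V,s)\to(M_p(A),s)$ form a $G$-torsor over
$W(R)[1/p]$. Every such torsor is trivial (Ansch\"utz 2022), and so we may identify
the two sides. At the generic point, $\Lambda$ lies in the $G$-orbit of
$\Lambda^\circ$. The Witt vector affine flag variety of an Iwahori subgroup of $P$ is
ind-projective (Bhatt and Scholze 2017, \S9). Hence $\Lambda=g\Lambda^\circ$ for some
$g\in G(W(R)[1/p])$, and we may assume that $g=1$. Now $\Phi=b'\sigma$ with
$b'\in G(W(R)[1/p])$, and $b'$ lies in the double coset of $b$ at the generic point.
As $\Omega$ is closed, the value of $b'$ at the closed point lies in $\Omega$. Thus
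$z$ satisfies (ii).
\end{proof}

Let $S_K(\Omega)$ be the perfection of this closed subset of $\cF$.

\begin{proposition}\label{rep}
The projective perfect variety $S_K(\Omega)$ represents the functor of families.
\end{proposition}

\begin{proof}
It carries a family by construction. Conversely, consider a family over $T$. Over a
perfect ring, $p$-divisible groups are equivalent to Dieudonn\'e modules (Gabber; see
Lau 2013, Theorem 6.4). Hence there is an abelian scheme in the isogeny class of $A$
with Dieudonn\'e module $N(\Lambda)$, and it is unique up to prime-to-$p$ isogeny. By
\ref{lattice} it defines a morphism $T\to\cM_\F$.

Let $T'$ be the locus in $T\times_{\cM}\cH$ on which the $K$-level structure coming
from $\cH$ is the given one. It is open and closed, hence finite over $T$. The map
$T'(\F)\to T(\F)$ is injective, because the level structure determines the
homomorphisms. It is surjective by the definition of a family and the choice of $n$.
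It is therefore an isomorphism on perfections, and we obtain $T\to\cH$. The chain
lifts this to $T\to\cF$, and the closed points of $T$ map into $S_K(\Omega)$. The two
constructions are inverse to each other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}{\rm(a,b)}]
Statement (a) is now clear, because the transition maps and the action of $G(\Af)$
affect only the level structure of a family.

For (b), let $\pi=\sigma^m$. The moduli problem depends on $(A_0,\lambda_0)$ only up
to isogeny and scaling, and the relative Frobenius isogeny identifies $A_0$ with its
conjugate by $\pi$, compatibly with the actions of $D$. Hence conjugation of families
by $\pi$ defines a $\pi$-semilinear automorphism $\theta$ of $S_K(\Omega)$. It
commutes with the maps in (a). The relative Frobenius isogeny of $A$ identifies the
conjugate of $(A,\eta K,\Lambda)$ with $(A,\eta K,\Phi^m\Lambda)$. Therefore $\theta$
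acts on $\LR_K(\Omega)$ as $\Phi^m$.

It remains to check that this descent datum is continuous. The data of \ref{aux}, and
the lines $W\epsilon_i$, are defined over a finite field. They give a model over a
finite field of $\cM_\F$, and of the flag bundle over it from which $\cF$ is pulled
back. A power of $\theta$ is compatible with the descent datum of this model. The
variety $S_K(\Omega)$ is finite over the perfection of the flag bundle, and so it has
only finitely many automorphisms over it. Hence a further power of $\theta$ is the
descent datum of a model of $S_K(\Omega)$ over a finite field. Since $S_K(\Omega)$ is
projective, $\theta$ is effective.
\end{proof}

\section{The local structure}

In this section we prove that $S(b)$ is smooth of dimension $d=d(b)$. Together with
\ref{local}, this is Theorem \ref{mainthm}(c). Let $S_0$ be $S(b)$ with its structure
of reduced subscheme of $\cF$, and let $z\in S_0(\F)$. We fix an isomorphism as in
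(ii) at $z$, so that $\Phi=b\sigma$ there.

\subsection{Deformations}

\begin{plain}\label{group}
Let $\cO$ be a power series ring over $W$ in finitely many variables, with $\sigma$
raising each variable to its $p$th power. Let $\cP$ be the group smoothening (Bosch
et al.\ 1990, 7.1, Theorem 5) of the closure of $G_B$ in
$\prod_r\GL(\Lambda^\circ_r)$, where $r$ runs over the jumps in $[0,1)$. Because
$\cO$ is a filtered colimit of smooth $W$-algebras, $\cP(\cO)$ is the stabilizer of
$\Lambda^\circ\otimes\cO$ in $G(\cO[1/p])$.

As $\Lambda'$ is close to $\Lambda^\circ$, whether $g\in\cP(\cO)$ preserves $\Lambda'$
depends only on its reduction $\bar g$ modulo $p$. Since $\cO/p$ is reduced, there is
a smooth subgroup $Q$ of $\cP_\F$ such that $g$ preserves $\Lambda'$ if and only if
$\bar g\in Q(\cO/p)$. Its codimension is $d$. Write
\[
\varphi(g)=b\,\sigma(g)\,b^{-1}.
\]
Then $g$ preserves $\Lambda'$ if and only if $\varphi(g)$ preserves $\Lambda^\circ$.

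Let $\mathfrak E$ be the ring of endomorphisms of $V_B$ that preserve
$\Lambda^\circ$. An element of $\varphi(\mathfrak E)$ maps $\Lambda^\circ_r$ into
$\Lambda^\circ_{r-1/2}$, and so
\begin{equation}\label{contr}
p\,\varphi(\mathfrak E)\subset\mathfrak E .
\end{equation}
\end{plain}

\begin{plain}\label{dwork}
Let $h\in\cP(\cO)$ with $h(0)=1$. There is a unique point $Y=Y_h$ of $G$, with
coefficients in the formal power series over $B$, such that
\[
Y(0)=1,\qquad Y=h\,\varphi(Y).
\]
It is the limit of the products $h\varphi(h)\cdots\varphi^n(h)$. The form
$\omega=dY\cdot Y^{-1}$ satisfies
\[
\omega=dh\cdot h^{-1}+h\,\varphi(\omega)\,h^{-1}.
\]
On $1$-forms, $\sigma$ is divisible by $p$ and raises the order of vanishing at the
origin. It follows from (\ref{contr}), by iteration, that $\omega$ has coefficients
in $\mathfrak E\otimes\cO$.

Thus $\nabla=d-\omega$ is a connection on $V\otimes\cO[1/p]$ that preserves
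$\Lambda^\circ$ and $s$. It is the only connection for which $\Phi=hb\sigma$ is
horizontal, and its formal horizontal sections are the $Yv$ with $v\in V_B$. We
denote the resulting $F$-isocrystal, with its tensors and its chain, by
$\mathcal V(h)$.
\end{plain}

\begin{lemma}\label{arcs}
{\rm(a)} There is a unique morphism $\gamma(h)\colon\Spec(\cO/p)\to S_0$, sending the
closed point to $z$, under which $(M_p(A),s,\Lambda)$ pulls back to $\mathcal V(h)$
compatibly with the identification at $z$.

{\rm(b)} We have $\gamma(h)=\gamma(h')$ if and only if $Y_{h'}=gY_h$ with
$g\in\cP(\cO)$. In this case $\bar g\in Q(\cO/p)$.

{\rm(c)} Each arc $\Spec\F[[t]]\to S_0$ through $z$ becomes of the form $\gamma(h)$
after a substitution $t\mapsto t^{p^n}$.
\end{lemma}

\begin{proof}
(a) Form $N(\Lambda^\circ)$ in $\mathcal V(h)\otimes H_p(A_0)$, interpreting
$\Phi^i\Lambda^\circ_r$ as an $\cO$-span. It is stable under $\nabla$, and it
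satisfies the inclusions of \ref{lattice}. Modulo $p$ it is an extension of a
submodule and a quotient of a Frobenius pull-back, and so $\nabla$ is
quasi-nilpotent. Thus it is a Dieudonn\'e crystal over $\cO/p$, with an action of
$\cO_E$ and a perfect pairing. Over $\cO/p$, Dieudonn\'e crystals are equivalent to
$p$-divisible groups (de Jong 1995, Main Theorem 1). By the Serre--Tate theorem and
Grothendieck's existence theorem, we get a unique morphism $\Spec(\cO/p)\to\cM_\F$.

By \ref{square}, the isocrystal of the pull-back of $C$ is
$\mathcal V(h)^{\otimes2}\otimes H_p(X_0)$. The structure maps at $z$ therefore extend
to horizontal $\Phi$-equivariant maps, and $n$ times these maps preserve the
crystals. By the same theorems they come from homomorphisms of abelian schemes. This
lifts the morphism uniquely to $\cH$, and the chain lifts it to $\cF$. Over the
perfection of $\cO/p$, condition (i) holds and $\Phi^{-1}\Lambda=\Lambda'$. Hence the
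morphism factors through $S_0$.

(b) By (a), equality means that there is an isomorphism
$\mathcal V(h)\to\mathcal V(h')$ that is the identity at the origin. Such an
isomorphism is an element $g\in\cP(\cO)$ with $Y_{h'}=gY_h$, and conversely. Then
$\varphi(g)=h'^{-1}gh$ lies in $\cP(\cO)$, and so $g$ preserves $\Lambda'$.

(c) Let $R$ be the perfection of $\F[[t]]$. It is strictly henselian, and so
\ref{local} gives an isomorphism $\psi$ over $W(R)$. The union of the rings
$W[[t^{1/p^n}]]$ is $p$-adically dense in $W(R)$. We may therefore approximate $\psi$,
modulo any power of $p$, by an isomorphism
$\Lambda^\circ_0\otimes\cO\to\Lambda_0$ defined over some $\cO=W[[t^{1/p^n}]]$. After
correcting this by \ref{hensel}(b), we obtain an isomorphism over $\cO$ that respects
the tensors and is congruent to $\psi$ modulo $p^2$. It carries $\Lambda^\circ$ to
$\Lambda$ and, over $W(R)$, $\Lambda'$ to $\Phi^{-1}\Lambda$. In terms of it,
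$\Phi=hb\sigma$ with $h\in\cP(\cO)$. Composing it with a constant element of $P$ that
preserves $\Lambda'$, we arrange that it is the fixed isomorphism at $z$. Then
$h(0)=1$, and the arc is $\gamma(h)$.
\end{proof}

\subsection{The versal family}

Choose $u\in\cP(W[[x_1,\dots,x_d]])$ with $u(0)=1$ such that the derivatives
$\partial_iu(0)$ reduce to a basis of a complement of $\Lie Q$ in $\Lie\cP_\F$. Note
that $\partial_iY_u(0)=\partial_iu(0)$.

\begin{lemma}\label{taylor}
Let $y\in(tW[[t]])^d$, and put $h_y=Y_u(y)\,\varphi(Y_u(y))^{-1}$. Then
$h_y\in\cP(W[[t]])$, and $\gamma(h_y)$ is the composite of $\gamma(u)$ with the arc
$\bar y$.
\end{lemma}

\begin{proof}
The pull-back of $\mathcal V(u)$ by $x\mapsto y$ has the constant chain
$\Lambda^\circ$ and the horizontal sections $Y_u(y)v$. Its Frobenius is therefore
$h_yb\sigma$, and we have only to prove that $h_y$ preserves $\Lambda^\circ$.

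Let $Y^\sigma$ be $Y_u$ with $\sigma$ applied to its coefficients. Then
\[
h_y=u(y)\cdot b\,\varepsilon\,b^{-1},\qquad
\varepsilon=Y^\sigma(y^p)\,Y^\sigma(\sigma y)^{-1}.
\]
All the series $\partial^IY_u\cdot Y_u^{-1}$ have coefficients in $\mathfrak E$,
because $\omega$ does. Moreover, $y^p-\sigma y\in(ptW[[t]])^d$, and $p^i/i!\in p\Z_p$
for $i\ge1$. By Taylor's formula, $\varepsilon$ and $\varepsilon^{-1}$ lie in
$1+p\,\sigma(\mathfrak E)\otimes W[[t]]$. Now apply (\ref{contr}).
\end{proof}

\begin{proposition}\label{versal}
The morphism $\Spec\F[[x_1,\dots,x_d]]\to\Spec\widehat\cO_{S_0,z}$ defined by
$\gamma(u)$ is a finite universal homeomorphism.
\end{proposition}

\begin{proof}
We first show that it is injective on arcs. Let $\bar y\ne\bar y'$ be arcs with the
same image. Choose lifts with $y'-y\equiv t^n\delta$ modulo $t^{n+1}$ and
$\bar\delta\ne0$. By \ref{taylor} and \ref{arcs}(b), $g=Y_u(y')Y_u(y)^{-1}$ lies in
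$\cP(W[[t]])$ and reduces into $Q$. But
\[
g\equiv1+t^n\sum\delta_i\,\partial_iu(0)\pmod{t^{n+1}},
\]
which contradicts the choice of $u$.

Next we show that every arc $\gamma(h)$ lifts. Write $Y=Y_h$, and suppose that
$Y\equiv Y_u(y)$ modulo $t^n$. This holds for $n=1$ and $y=0$. Then
$\varphi(Y)\equiv\varphi(Y_u(y))$ modulo $t^{n+1}$, and so
\[
Y\,Y_u(y)^{-1}\equiv h\,h_y^{-1}\equiv1+t^nX\pmod{t^{n+1}},
\]
where $X\in\Lie\cP$ because $h$ and $h_y$ lie in $\cP(W[[t]])$. Write
$X=X'+\sum\delta_i\partial_iu(0)$ with $\delta_i\in W$ and $\bar X'\in\Lie Q$. As
$\cP$ and $Q$ are smooth, there is a $g\in\cP(W[[t]])$ such that $\bar g$ lies in
$Q(\F[[t]])$ and $g\equiv1+t^nX'$ modulo $t^{n+1}$. Replace
\[
(Y,\ h,\ y)\quad\text{by}\quad(g^{-1}Y,\ g^{-1}h\varphi(g),\ y+t^n\delta).
\]
The new $h$ again lies in $\cP(W[[t]])$, the arc $\gamma(h)$ is unchanged, and the
congruence now holds modulo $t^{n+1}$. In the limit, $Y=Y_u(y)$, and so the arc is the
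image of $\bar y$.

In the spectrum of a complete noetherian local ring with residue field $\F$
containing $\F$, the images of the arcs are dense. By the injectivity, the fibre of
our morphism over the closed point is a single point, and so the morphism is finite.
By the lifting property and \ref{arcs}(c), it is surjective. By the injectivity
again, the diagonal of its fibre square is surjective, and so it is radicial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}{\rm(c)}]
Let $O$ be the henselization of $\cO_{S_0,z}$, and let $y_1,\dots,y_k$ generate its
maximal ideal. By \ref{versal}, $O$ has dimension $d$, and its completion $\widehat O$
is a subring of $\F[[x]]$ containing the elements $g_i=x_i^{p^n}$ for some $n$. Each
$y_l$ is an $\widehat O$-linear combination of finitely many nonconstant monomials
$x^I$. Hence there are equations in $\widehat O$
\[
y_l^{p^n}=\sum_{I\ne0}c_{lI}^{p^n}\,g^I .
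\]
By Artin approximation these have a solution $(g_i,c_{lI})$ in $O$, with the $g_i$ in
the maximal ideal. The maximal ideal of the subring
$O[g_1^{1/p^n},\dots,g_d^{1/p^n}]$ of the perfection of $O$ is then generated by $d$
elements. This subring is therefore regular. It is finite over $O$ and has the same
perfection, and so $S(b)$ is smooth of dimension $d$ at $z$.
\end{proof}

\paragraph{Notes.}
The induction in \ref{versal} is modelled on Faltings's construction of versal
deformations of $p$-divisible groups with tensors (Faltings 1999, \S7), and
\ref{dwork} is Dwork's trick. In Faltings's setting the group is reductive over $W$
and the Hodge cocharacter is minuscule. Here the estimate (\ref{contr}) replaces
those hypotheses.

\section{Hyperspecial level}

Let $G_0$ be a connected reductive group over a totally real field $F$, let
$G=\Res_{F/\Q}G_0$, and let $\xi$ be as in \ref{Gmot}. Suppose that $p$ is unramified
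in $F$ and that $G_0$ is split at the primes over $p$, and fix split models at those
primes. Let $\fp|p$ have residue degree $f$, and let $\mu\ne0$ be a dominant
cocharacter of a split maximal torus $T$ of $G_0$ at $\fp$.

The group $G_B$ is a product of copies of $G_0$, of which $f$ lie over $\fp$. We index
these by $\Z/f\Z$, so that $\sigma$ adds $1$ to the index, and we regard $\mu$ as a
cocharacter of the factor with index $0$. Define
\[
X_\mu(M)=\{\psi\mid b_\psi\in G(W)\,\mu(p)\,G(W)\}/G(W),
\]
and define $\LR_K(\mu)$ as in \ref{sets}, with $X_\mu(M)$ in place of $X_\Omega(M)$.
Fix a quadratic representation $V_0$ of $G_0$, and let
\[
c(\mu)=\max\{\,|\langle\chi,\mu\rangle|\ :\ \chi\text{ a weight of }V_0\,\}.
\]
If $G_0$ and $V_0$ are obtained by base change from $\Q$, then $c(\mu)$ does not depend
on $F$.

\begin{theorem}\label{hyp}
Suppose that $f\ge4c(\mu)$. For all sufficiently small $K$ there is a smooth
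quasi-projective perfect variety $S_K$ over $\F_{p^f}$, empty or of pure dimension
$\langle2\rho,\mu\rangle$, such that $S_K(\F)=\LR_K(\mu)$ and the Frobenius map is
$\Phi^f$. The $S_K$ form a tower with finite \'etale transition maps on which $G(\Af)$
acts. Moreover:
\begin{enumerate}
\item[\rm(a)] The tower is open in a tower of projective perfect varieties with an
action of $G(\Af)$. These can be chosen smooth if
$f\ge4c(\mu)+\langle2\rho,\mu\rangle$.
\item[\rm(b)] If $G(\R)$ is compact, $\xi$ is the forgetful functor, and $\mu$ lies in
the coroot lattice, then $S_K$ is nonempty.
\end{enumerate}
\end{theorem}

\begin{proof}
At each prime over $p$, choose a lattice $\bigoplus V_\chi$ in $V_0$ that is stable
under the split model. For $x\in X_*(T)_\R$, define a chain by
\[
\Lambda^x_r=\bigoplus_\chi p^{\lceil r-\langle\chi,x\rangle\rceil}\,V_\chi\otimes W .
\]
This extends to an injective equivariant map from the extended building of $G_0$ over
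$B$ to the set of chains (Landvogt 2000). We identify points of the building with
their chains. In particular, $\mu(p)x=x-\mu$.

Choose $0=t_0\le t_1\le\cdots\le t_f=1$ with $t_{i+1}-t_i\le1/(4c(\mu))$, and put
$x_i=t_i\mu$. Let $\Lambda^\circ$ be the chain that is $x_i$ on the factor with index
$i$, for $0\le i<f$, and is $0$ on the factors not over $\fp$. Let $b=\mu(p)$. Then
$(b\sigma)^{-1}\Lambda^\circ$ is $x_{i+1}$ on the factor with index $i$, and $0$ on the
remaining factors. Hence $b$ is small. As $\sigma^f$ fixes $\Lambda^\circ$ and $b$,
Theorem \ref{mainthm} and \ref{quad}(c) give a smooth variety $S_K(b)$ over
$\F_{p^f}$. It is open in the projective variety defined by the closure of the double
coset.

Its dimension is the sum over $i$ of the number of affine roots that are $\ge0$ at
$x_i$ and $<0$ at $x_{i+1}$. Since the $x_i$ lie in order on a segment, this is the
number of affine roots that are $\ge0$ at $0$ and $<0$ at $\mu$. It equals
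$\langle2\rho,\mu\rangle$.

Fix $M$. At the primes other than $\fp$, the conditions defining $X_\mu(M)$ and the
points of $S_K(b)$ are the same. At $\fp$, a point of $S_K(b)$ gives points
$z_0,\dots,z_{f-1}$ of the $f$ buildings attached to $\omega_p\circ M$. The condition on
them is that each pair $(z_i,\Phi^{-1}z_{i+1})$, with $z_f=z_0$, has the relative
position of $(x_i,x_{i+1})$. Thus
\[
z_0,\ \Phi^{-1}z_1,\ \dots,\ \Phi^{-f}z_f
\]
are the corners of a path of length $|\mu|$ in a single building, for a fixed
Weyl-invariant metric. On the other hand, an element of $X_\mu(M)$ gives a point $z_0$
such that $(z_0,\Phi^{-f}z_0)$ has the relative position of $(0,\mu)$.

Let $\lambda$ be the dominant cocharacter giving the relative position of the ends of
the path. Then $|\lambda|\le|\mu|$. Equality holds if and only if the path is a
geodesic, and then $\lambda=\mu$. A geodesic in a building is determined by its ends,
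and conversely each element of $X_\mu(M)$ gives points $z_i$ by subdividing the geodesic
from $z_0$ to $\Phi^{-f}z_0$. Therefore $\LR_K(\mu)$ is the subset of $S_K(b)(\F)$ on
which $|\lambda|=|\mu|$, compatibly with $\Phi^f$ and $G(\Af)$.

By \ref{local}, $\lambda$ is given \'etale locally by a morphism to the affine
Grassmannian. Under specialization $\lambda$ decreases in the dominance order, and so
$|\lambda|$ does not increase. Hence the subset is open. We take it for $S_K$.

To complete (a), note that there are at most $\langle2\rho,\mu\rangle$ values of
$t\in(0,1)$ at which $t\mu$ crosses a wall. If $f\ge4c(\mu)+\langle2\rho,\mu\rangle$,
we can include all of them among the $t_i$. Then $x_i$ and $x_{i+1}$ lie in a common
closed alcove. Hence $P\cap b\,\sigma(P)b^{-1}$ contains an Iwahori subgroup, the double
coset of $b$ is closed, and $S_K(b)$ is projective.

For (b), the trivial $G$-motive is admissible, and its set $X^p$ is nonempty. Its set
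$X_\mu$ is nonempty if some element of $G_0(W)\mu(p)G_0(W)$ is $\sigma^f$-conjugate to
$1$. Take $\mu(p)\dot w$, where $\dot w$ represents a Coxeter element in the simply
connected cover of the derived group. This element comes from that cover, and its Newton
point is zero. It is therefore $\sigma^f$-conjugate to $1$ (Kottwitz 1985).
\end{proof}

\begin{example}
Let $G_0$ be a group of type $G_2$, $F_4$, or $E_8$ over $F$ that is compact at all
real primes. It is split at every finite prime, and we can take $V_0=\Lie G_0$ by
\ref{quad}(b). Every cocharacter lies in the coroot lattice, and
$c(\mu)=\langle\theta,\mu\rangle$, where $\theta$ is the highest root. Thus Theorem
\ref{hyp} gives a nonempty variety for each $\mu$, at every prime $\fp$ of degree at
least $4\langle\theta,\mu\rangle$ over a prime $p$ unramified in $F$.
\end{example}

\begin{example}
Suppose instead that $p$ is totally ramified in $F$, that $G_0$ is split at the prime
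$\fp$ over $p$, and that $[F:\Q]\ge4c(\mu)$. Let $\varpi$ be a prime element at $\fp$.
Take for $\Lambda^\circ$ the chain of the multiples of a Chevalley lattice by the powers
of $\varpi$, indexed so that $\Lambda^\circ_{r+1/[F:\Q]}=\varpi\Lambda^\circ_r$. Then
$\mu(\varpi)$ is small. By Theorem \ref{mainthm}, the set defined by the whole closed
Schubert variety of $\mu$ is the set of $\F$-points of a projective variety over $\F_p$.
\end{example}

\paragraph{Notes.}
We have not treated primes of small degree. In particular, for an exceptional group over
$\Q$ itself the theorem says nothing. The method requires that $M(V)\otimes M(V)$ become
the motive of an abelian variety after a constant twist, and this fails when the slopes
are large. Presumably the general case needs families of motives that are not abelian,
although their fibres at closed points are.

Nor have we constructed anything in characteristic zero. When $G$ and $\mu$ do come from
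a Shimura datum, we have not compared $S_K$ with the reduction of the Shimura variety or
with the models of B\"ultel (2008).

\section*{References}
\begingroup
\small\parindent=0pt\parskip=3pt

Ansch\"utz, J. 2022. Extending torsors on the punctured $\Spec(A_{\inf})$.
J. Reine Angew. Math. 783. arXiv:1804.06356.

Arasteh Rad, E. and Hartl, U. 2016. The conjecture of Langlands and Rapoport for the
moduli stacks of $G$-shtukas. arXiv:1605.01575.

Bhatt, B. and Scholze, P. 2017. Projectivity of the Witt vector affine Grassmannian.
Invent. Math. 209.

Bosch, S., L\"utkebohmert, W., and Raynaud, M. 1990. N\'eron models. Springer.

B\"ultel, O. 2005. Construction of abelian varieties with given monodromy.
Geom. Funct. Anal. 15. arXiv:1305.1024.

B\"ultel, O. 2008. PEL moduli spaces without $\mathbb C$-valued points. arXiv:0808.4091.

de Jong, A. J. 1995. Crystalline Dieudonn\'e module theory via formal and rigid
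geometry. Publ. Math. IH\'ES 82.

Deligne, P. 1982. Hodge cycles on abelian varieties. In Lecture Notes in Math. 900.

Faltings, G. 1999. Integral crystalline cohomology over very ramified valuation rings.
J. Amer. Math. Soc. 12.

Kempf, G. and Ness, L. 1979. The length of vectors in representation spaces.
In Lecture Notes in Math. 732.

Kisin, M. 2010. Integral models for Shimura varieties of abelian type.
J. Amer. Math. Soc. 23.

Kisin, M. 2017. Mod $p$ points on Shimura varieties of abelian type.
J. Amer. Math. Soc. 30.

Kisin, M., Shin, S. W., and Zhu, Y. 2021. The stable trace formula for Shimura varieties
of abelian type. arXiv:2110.05381.

Kottwitz, R. 1985. Isocrystals with additional structure. Compositio Math. 56.

Kottwitz, R. 1992. Points on some Shimura varieties over finite fields.
J. Amer. Math. Soc. 5.

Landvogt, E. 2000. Some functorial properties of the Bruhat--Tits building.
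J. Reine Angew. Math. 518.

Langlands, R. P. and Rapoport, M. 1987. Shimuravariet\"aten und Gerben.
J. Reine Angew. Math. 378.

Lau, E. 2013. Smoothness of the truncated display functor. J. Amer. Math. Soc. 26.

Milne, J. S. 1994. Motives over finite fields. In Proc. Sympos. Pure Math. 55, Part 1.

Milne, J. S. 1999. Lefschetz motives and the Tate conjecture. Compositio Math. 117.

Milne, J. S. 2002. Polarizations and Grothendieck's standard conjectures.
Ann. of Math. 155.

Milne, J. S. 2003. Gerbes and abelian motives. arXiv preprint.

Milne, J. S. 2007. Points on Shimura varieties over finite fields: the conjecture of
Langlands and Rapoport. arXiv:0707.3173.

Milne, J. S. 2026. On the Hodge, Tate, and standard conjectures for abelian varieties.
arXiv:2612.32557.

OpenAI 2026a. The rational Hodge conjecture for CM abelian varieties.
Preprint, github.com/openai/math.

OpenAI 2026b. Milne's rationality conjecture for abelian varieties.
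Preprint, github.com/openai/math.

Scholze, P. 2018. $p$-adic geometry. In Proceedings of the International Congress of
Mathematicians, Rio de Janeiro.

Serre, J-P. 1997. Galois cohomology. Springer.

Vasiu, A. and Zink, T. 2010. Purity results for $p$-divisible groups and abelian schemes
over regular bases of mixed characteristic. Doc. Math. 15.

\endgroup

\end{document}
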